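\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\ta}{\widetilde{\alpha}}
\newcommand{\tO}{\widetilde{\Omega}}
\newcommand{\Gr}{\mathsf{Gr}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}

\title{On divisible domains in real flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a flag manifold of a split real simple Lie group, other than a projective space. We show that a domain which is bounded in an affine chart of $X$ and has a cocompact automorphism group is symmetric. In particular, for $p,q\geqslant 2$, every such domain in the Grassmannian of $p$-planes of $\R^{p+q}$ is a copy of the symmetric space of $\mathsf{SO}(p,q)$. This answers a question of van Limbeek and Zimmer for all split groups, with no convexity assumption.
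\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to answer the following question, which goes back to van Limbeek and Zimmer \cite{LZ,Zimmer}, for all split groups, and in particular for all real Grassmannians.
\medskip

\noindent\textbf{Question of van Limbeek and Zimmer:} \emph{Let $G$ be a simple Lie group of real rank at least two and let $G/P$ be a flag manifold which is not a real projective space. Is every proper divisible domain of $G/P$ homogeneous?}
\medskip

A \emph{domain} is a non-empty connected open subset $\Omega\subset G/P$. It is \emph{proper} if its closure lies in an affine chart, that is, in the set of flags transverse to a given opposite flag. Let $\Aut(\Omega)$ be the stabilizer of $\Omega$ in $G$. The domain is \emph{quasi-homogeneous} if $\Aut(\Omega)$ acts cocompactly on it, and \emph{divisible} if a discrete subgroup of $\Aut(\Omega)$ does. Real projective spaces contain many proper divisible domains which are not homogeneous; see Benoist's survey \cite{Bsurvey}.

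Van Limbeek and Zimmer \cite{LZ} gave a positive answer for domains of $\Gr_p(\R^{2p})$, $p\geqslant2$, which are convex in an affine chart. Zimmer \cite{Zimmer} showed that there is no proper quasi-homogeneous domain when the parabolic subgroup $P$ is not maximal. Galiay \cite{Galiay} settled the case of Shilov boundaries of Hermitian symmetric spaces of tube type, and Chalumeau and Galiay \cite{CG} that of the Einstein universes, in both cases under a hypothesis weaker than cocompactness. To our knowledge, the question has remained open for $\Gr_p(\R^{p+q})$ with $2\leqslant p<q$, even for convex domains.

We say that $G/P$ is of \emph{real type} if $P$ is the maximal parabolic subgroup defined by a simple restricted root of multiplicity one. When $G$ is split, every maximal parabolic subgroup has this property.

\begin{theorem}\label{main}
Let $G$ be a connected simple Lie group with trivial center and $X=G/P$ a flag manifold of real type. Assume that $(G,X)$ is not $\mathsf{PSL}(n,\R)$ acting on the lines or on the hyperplanes of $\R^n$. If $\Omega\subset X$ is a proper quasi-homogeneous domain, then the unipotent radical of $P$ is abelian and $\Omega$ is symmetric.
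\end{theorem}

\noindent Here \emph{symmetric} means that $\Aut(\Omega)$ is transitive on $\Omega$, with compact stabilizers, and that each point of $\Omega$ is an isolated fixed point of an involution of $X$ which preserves $\Omega$ and is induced by an automorphism of $G$. Together with Zimmer's theorem, this gives a complete answer for split groups.

\begin{corollary}\label{split}
Let $G$ be a connected split real simple Lie group with trivial center and $G/P$ a flag manifold which is not a projective space. Every proper quasi-homogeneous domain of $G/P$ is symmetric. There is no such domain unless $P$ is maximal with abelian unipotent radical.
\end{corollary}

Let $\mathcal B_{p,q}\subset\Gr_p(\R^{p+q})$ be the set of $p$-planes on which the standard quadratic form of signature $(p,q)$ is positive definite.

\begin{corollary}\label{grass}
Let $p,q\geqslant2$. Every proper quasi-homogeneous domain of $\Gr_p(\R^{p+q})$ is a $\mathsf{PGL}(p+q,\R)$-translate of $\mathcal B_{p,q}$. A closed connected manifold locally modeled on $\Gr_p(\R^{p+q})$, whose developing image is proper, is a quotient of $\mathcal B_{p,q}$.
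\end{corollary}

The proof builds on the idea used by Tsouvalas \cite{Tsouvalas} to restrict Anosov subgroups of $\mathsf{SL}(4q+2,\R)$. A connected invariant set in an affine chart spans an invariant properly convex cone. Such a cone makes leading eigenvalues positive, and this positivity can be played against an invariant skew-symmetric form. In \cite{Tsouvalas} the last two steps rest on work of Benoist \cite{B0,B3}, and the form is the wedge product on an odd exterior power. We use the alternating form $\langle Z_1,[Z_2,Z_3]\rangle$ on the Lie algebra of $G$. The normals to $\partial\Omega$ turn out to be nilpotent elements of the Lie algebra which map the closed cone into itself. Positivity of the leading eigenvalue of a product $e_1e_2e_3$ of three normals says that $\langle e_1,[e_2,e_3]\rangle\geqslant0$. By skew-symmetry this number is zero, so brackets of normals are tangent to $\partial\Omega$ and generate automorphisms of $\Omega$.

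We also use the projective lines contained in $X$, as do \cite{LZ,Galiay,CG}. These lines are the reason for the multiplicity hypothesis. We do not treat roots of higher multiplicity, such as those defining quaternionic Grassmannians.

\section{Background}

This section fixes notation for flag manifolds and records what we need about convex cones and about vector fields tangent to closed sets. Throughout, $G$ and $X$ are as in Theorem \ref{main}.

\subsection{Flag manifolds and photons.}\label{flags}
Fix a Cartan subspace $\mathfrak a$ of the Lie algebra $\g$ of $G$ and a set $\Delta$ of simple restricted roots, with highest root $\ta$. Let $\alpha\in\Delta$ be the root defining $P$, so that $\dim\g_\alpha=1$. Write $n(\beta)$ for the coefficient of $\alpha$ in a root $\beta$. The Lie algebra of $P$ is
$$\p=\g_0\oplus\bigoplus_{n(\beta)\geqslant0}\g_\beta,$$
and the unipotent radical of $P$ is abelian exactly when $n(\ta)=1$.

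The root $\alpha$ is the restriction of a single root of $\g_\C$, which is simple. The corresponding fundamental representation has a real form $V$, in which $P$ is the stabilizer of the highest weight line $[v]$; see \cite{Tits}. We identify $X$ with the orbit $G[v]\subset\PP(V)$. For a Grassmannian this is the Pl\"ucker embedding. Since $V$ is irreducible and $X$ is connected and analytic, every non-empty open subset of $X$ spans $V$. The tangent space at $x$ to the cone over $X$ is $\g x$. We regard a covector at $[x]\in X$ as a linear form on $\g$ vanishing on the stabilizer of $[x]$.

The root spaces $\g_{\pm\alpha}$ generate a copy of $\mathfrak{sl}(2,\R)$, under which $v$ generates a two-dimensional module. Hence $X$ contains a projective line. Its $G$-translates are called \emph{photons}. Their tangent directions span a $G$-invariant distribution $\mathcal D\subset TX$, given at $[v]$ by $\bigoplus_{n(\beta)=1}\g_{-\beta}$. This subspace generates the Lie algebra $\bigoplus_{n(\beta)>0}\g_{-\beta}$, so $\mathcal D$ is bracket generating.

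For a non-empty subset $\Theta\subset\Delta$, let $H_\Theta\in\mathfrak a$ be the element on which the roots of $\Theta$ are equal to $1$ and the other simple roots vanish. Let $V^+$ and $V^-$ be the eigenspaces of $H_\Theta$ in $V$ for its largest and smallest eigenvalues, and let $d_\Theta>0$ be the difference of these eigenvalues. Let $V'$ be the sum of the eigenspaces other than $V^-$. We use three standard facts.

\begin{fact}\label{roots}
\textup{(i)} The centralizer of $H_\Theta$ in $\g$ acts irreducibly on $V^+$ and on $V^-$. The centralizer of $H_\Theta$ in $G$ is transitive on $X\cap\PP(V^+)$.

\noindent\textup{(ii)} If $n(\ta)=1$, then $\alpha$ is orthogonal to $\ta$.

\noindent\textup{(iii)} Suppose that $\dim\g_{\ta}=1$, and let $\mathcal N$ be the set of $G$-conjugates of non-zero elements of $\g_{\ta}$. Then $\PP(\mathcal N)$ is compact, and there is a non-zero multiple $\langle\cdot,\cdot\rangle$ of the Killing form such that
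$$[e,[e,Z]]=-2\langle e,Z\rangle e\qquad\text{for all }e\in\mathcal N,\ Z\in\g.$$
\end{fact}

The transitivity in (i) follows from the Bruhat decomposition. For (ii), a simple root which has coefficient one in $\ta$ and is not orthogonal to $\ta$ is an end node of a diagram of type $\mathsf A$. With multiplicity one, this is the case excluded in Theorem \ref{main}.

\subsection{Convex cones.}\label{cones}
Let $C\subset V$ be a non-empty open convex cone whose closure contains no line. The group of projective automorphisms of $\PP(C)$ acts properly on $\PP(C)$. Write $x\preceq y$ when $y-x\in\overline C$. The \emph{open face} of $x\in\overline C$ is
$$F(x)=\{y\in V:\ \lambda^{-1}x\preceq y\preceq\lambda x\text{ for some }\lambda\geqslant1\}.$$
It is open in its linear span, and it contains every convex subset of $\overline C$ which contains $x$ and is open in its own span. If $y\in\overline{F(x)}\smallsetminus F(x)$, then $\dim F(y)<\dim F(x)$.

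We call an endomorphism of $V$ \emph{positive} if it maps $\overline C$ into itself. The kernel of a non-zero positive endomorphism does not meet $C$. The next statement is the Perron--Frobenius theorem for cones. For automorphisms of $C$ it is \cite[Lemma 3.2]{B3}, the form used in \cite{Tsouvalas}.

\begin{theorem}[\cite{Birkhoff}]\label{PF}
The spectral radius of a positive endomorphism is one of its eigenvalues.
\end{theorem}

\subsection{The theorem of Bony and Brezis.}
Let $U\subset X$ be open. A non-zero covector $\theta$ at a point $z\in\partial U$ is an \emph{inner normal} of $U$ if there is a smooth function $f$, defined near $z$, with $f(z)=0$, $d_zf=\theta$ and $\{f>0\}\subset U$. In that case, a smooth function which is non-negative on $U$ and vanishes at $z$ has a multiple of $\theta$ as its differential at $z$.

\begin{theorem}[\cite{Bony,Brezis}]\label{BB}
Let $U\subset O$ be open subsets of $X$ and $Y$ a smooth vector field on $O$. Suppose that $\theta(Y)=0$ for every inner normal $\theta$ of $U$ at a point of $O$. Then every integral curve of $Y$ which meets $O\smallsetminus U$ is contained in $O\smallsetminus U$.
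\end{theorem}

\begin{fact}\label{chow}
Let $O\subset X$ be a domain and $U\subsetneq O$ a non-empty open subset. Then $U$ has an inner normal, at some point $z\in O\cap\partial U$, which does not vanish on $\mathcal D$. At any point $z$ with such a normal, some photon contains an open arc in $U$ ending at $z$.
\end{fact}

\begin{proof}
By the Chow--Rashevskii theorem \cite{Chow}, any two points of $O$ are joined in $O$ by a concatenation of integral curves of sections of $\mathcal D$. So the first assertion follows from Theorem \ref{BB}. For the second, take a photon through $z$ on which the normal does not vanish.
\end{proof}

\section{Proof of the main result}

From now on $\Omega\subset X$ is a proper quasi-homogeneous domain. An affine chart of $X$ is the complement of a hyperplane section, so there is $\xi\in V^*$ which vanishes nowhere on $\overline\Omega$. Put
$$\tO=\{c\in V:\ [c]\in\Omega,\ \xi(c)>0\},$$
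and let $C$ be the interior of the convex hull of $\tO$. It is non-empty because $\tO$ spans $V$, and $\overline C$ contains no line because $\overline\Omega$ is compact. We always represent points of $\overline\Omega$ by vectors of $\overline C$.

\begin{lemma}\label{cone}
Every element of $\Aut(\Omega)$ has a lift to $\mathsf{GL}(V)$ preserving $C$, and $\Omega$ is a connected component of $X\cap\PP(C)$. In particular, $\Aut(\Omega)$ acts properly on $\Omega$.
\end{lemma}

\begin{proof}
Since $\tO$ is connected, a lift of an automorphism maps it onto $\tO$ or onto $-\tO$. After a change of sign, the lift preserves $\tO$ and hence $C$.

Suppose that $\tO$ meets $\partial C$. Then some non-zero linear form $\varphi$ is non-negative on $\tO$ and vanishes at one of its points. Apply Fact \ref{chow} to $O=\Omega$ and $U=\Omega\cap\{\varphi\neq0\}$. We get a photon on which $\varphi$ is not identically zero, but vanishes at a point of $\Omega$. Then $\varphi$ changes sign on $\tO$, a contradiction. So $\Omega\subset\PP(C)$.

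The group $\Aut(\Omega)$ acts properly on $\PP(C)$ and cocompactly on $\Omega$. Therefore $\Omega$ is closed in $\PP(C)$. It is also connected and open in $X$.
\end{proof}

Say that $[x]\in\partial\Omega$ is \emph{visible} from $[c]\in\Omega$ if the projective line through $[x]$ and $[c]$ is contained in $X$. Then $c\in\g x$, and $x+tc\in\tO$ for all $t>0$ by Lemma \ref{cone}. The next lemma shows that visible points lie in large faces. The description of a face by limits of automorphisms is familiar from convex projective geometry; see for instance \cite{IZ}.

\begin{lemma}\label{visible}
Let $[x]\in\partial\Omega$ be visible from $[c]\in\Omega$. After conjugating the choices of \S\ref{flags} by an element of $G$, we have $[x]=[v]$, and there is a non-empty $\Theta\subset\Delta$ such that:

\noindent\textup{(i)} $F(x)$ is an open subset of $V^+$;

\noindent\textup{(ii)} $V'$ is the kernel of a positive endomorphism $\pi'$;

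\noindent\textup{(iii)} $\ta(H_\Theta)=d_\Theta$, so that every element of $\g_{\ta}$ vanishes on $V'$ and maps $V$ into $V^+$.
\end{lemma}

\begin{proof}
Let $x_j=x+c/j$. By cocompactness, along a subsequence we can write $x_j=s_j\gamma_jc_j$, where $s_j>0$, the $\gamma_j$ are positive lifts of elements of $\Aut(\Omega)$, and $c_j\to c_\infty\in\tO$. Take Cartan decompositions $k_j\exp(H_j)k_j'$ of these elements of $G$. Passing to a further subsequence, we may assume that $k_j\to k$, that $k_j'$ converges, and that for each $\delta\in\Delta$ the numbers $\delta(H_j)\geqslant 0$ converge or tend to infinity. Let $\Theta$ be the set of $\delta$ for which they tend to infinity. It is non-empty since $[x]\notin\Omega$.

We may also assume that the limits
$$\pi=\lim_j\frac{\gamma_j}{\|\gamma_j\|},\qquad\pi'=\lim_j\frac{\gamma_j^{-1}}{\|\gamma_j^{-1}\|}$$
exist. They are positive, the image of $\pi$ is $kV^+$, and the kernel of $\pi'$ is $kV'$. Since $\pi c_\infty\neq0$, the vector $x$ is a positive multiple of $\pi c_\infty$. We conjugate our choices by $k$ and then, using Fact \ref{roots}(i), by an element centralizing $H_\Theta$. This gives $[x]=[v]$, $\pi(V)=V^+$ and (ii).

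The set $\pi(C)\subset\overline C$ is convex, open in $V^+$, and contains $x$. Hence it lies in $F(x)$. Conversely, suppose that $\lambda^{-1}x\preceq y\preceq\lambda x$ with $\lambda\geqslant1$. The vectors $w_j=s_j^{-1}\gamma_j^{-1}(y+c/j)$ satisfy $\lambda^{-1}c_j\preceq w_j\preceq\lambda c_j$, so they accumulate at some $w\in C$. Then $y$ is a positive multiple of $\pi w$. Thus $F(x)=\pi(C)$, which proves (i).

For every root $\beta$ with $n(\beta)>0$ we have $\g_{-\beta}x\neq0$, and hence $\beta(H_\Theta)\leqslant d_\Theta$. The vector $c$ belongs to $\g x$, and by (ii) it does not belong to $V'$. So equality holds for some such $\beta$. It then holds for the highest root, which proves (iii).
\end{proof}

\begin{lemma}\label{normal}
We have $\dim\g_{\ta}=1$ and $n(\ta)=1$, and $e^2=0$ on $V$ for every $e\in\mathcal N$. Let $\mathcal E$ be the set of elements of $\mathcal N$ which act on $V$ as positive endomorphisms. Then:

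\noindent\textup{(i)} every inner normal of $\Omega$ is proportional to $\langle e,\cdot\rangle$ for some $e\in\mathcal E$;

\noindent\textup{(ii)} for every $[x]\in\partial\Omega$ there is $e\in\mathcal E$ with $x\in eV$.
\end{lemma}

\begin{proof}
Let $\theta$ be an inner normal of $\Omega$ at a point $[x]$, and suppose that $\theta$ does not vanish on $\mathcal D$. By Fact \ref{chow}, such points $[x]$ are dense in $\partial\Omega$, and $[x]$ is visible from some $[c]\in\Omega$. We use the notation of Lemma \ref{visible}.

\emph{Step 1: the normal is a highest root vector.} If $\varphi\in V^*$ is non-negative on $C$, the function $[y]\mapsto\varphi(\pi'y)/\xi(y)$ is non-negative on $\Omega$. It vanishes at $[x]$, since $x\in V^+\subset V'$. So its differential at $[x]$ is a multiple of $\theta$. These forms $\varphi$ span $V^*$, so the map $Z\mapsto\pi'(Zx)$ vanishes on $\ker\theta$. This map is non-zero, because $c\in\g x$ and $\pi'c\neq0$. Therefore
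$$\ker\theta=\{Z\in\g:\ Zx\in V'\}=\p\oplus\bigoplus_{n(\beta)>0,\ \beta(H_\Theta)<d_\Theta}\g_{-\beta}.$$
This space is a hyperplane of $\g$. Hence $\ta$ is the only root $\beta$ with $n(\beta)>0$ and $\beta(H_\Theta)=d_\Theta$, the space $\g_{\ta}$ is a line $\R e$, and $\theta$ is proportional to $\langle e,\cdot\rangle$. As $\theta$ does not vanish on $\mathcal D$, we get $n(\ta)=1$. Lemma \ref{visible}(iii) gives $e^2=0$ on $V$. Let $m$ be the rank of $e$ on $V$. It is the same for all elements of $\mathcal N$.

\emph{Step 2: $eV=V^+$ and $\ker e=V'$.} Every $\delta\in\Delta\smallsetminus\Theta$ is orthogonal to $\ta$. For $\delta=\alpha$ this is Fact \ref{roots}(ii). If it failed for some $\delta\neq\alpha$, then $\beta=\ta-\delta$ would be a second root with $n(\beta)>0$ and $\beta(H_\Theta)=d_\Theta$. Consequently the centralizer of $H_\Theta$ in $\g$ normalizes $\R e$. It thus preserves the kernel and the image of the non-zero map $e:V^-\to V^+$. By Fact \ref{roots}(i), this map is an isomorphism.

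In particular, $F(x)$ is open in $eV$ and has dimension $m$, and $\ker e=\ker\pi'$ does not meet $C$.

\emph{Step 3: positivity.} Since $ex=0$ and $[e,\g]\subset\p$, the map $e$ sends $\g x$ into $\R x$. Since $ec\neq0$, we can rescale $e$ so that $ec=x$. The set
$$U=\{c'\in\tO:\ ec'\in F(x)\}$$
is then non-empty and open in $\tO$. We claim that it is closed.

Let $c'\in\tO$ lie in the closure of $U$, and put $x'=ec'$. This is a non-zero vector of $\overline{F(x)}\subset\partial C$. As $c'+tx'=\exp(te)c'$, the line through $[c']$ and $[x']$ is contained in $X$. For $t\geqslant0$ the vector $c'+tx'$ is in $C$, hence in $\tO$ by Lemma \ref{cone}. So $[x']$ is a point of $\partial\Omega$ visible from $[c']$. Parts (i) and (iii) of Lemma \ref{visible}, applied to $[x']$, give
$$\dim F(x')\geqslant m=\dim F(x).$$
This forces $x'\in F(x)$ and proves the claim.

By connectedness $U=\tO$. Hence $e$ maps $\tO$, and therefore $\overline C$, into $\overline C$. Thus $e\in\mathcal E$ and $x\in eV$.

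Since $n(\ta)=1$, we have $\mathcal D=TX$. So the argument applies to every inner normal, which proves (i). It also proves (ii) on a dense subset of $\partial\Omega$. The general case follows by taking limits, because $\PP(\mathcal N)$ is compact, positivity is a closed condition, and the rank is constant on $\mathcal N$.
\end{proof}

Combining $e^2=0$ with Fact \ref{roots}(iii), we obtain the following identity between endomorphisms of $V$:
\begin{equation}\label{eZe}
eZe=\langle e,Z\rangle\, e\qquad\text{for all }e\in\mathcal N,\ Z\in\g.
\end{equation}
We can now confront positivity with skew-symmetry.

\begin{lemma}\label{skew}
For all $e_1,e_2,e_3\in\mathcal E$ we have $\langle e_1,[e_2,e_3]\rangle=0$.
\end{lemma}

\begin{proof}
Put $\tau=\langle e_1,[e_2,e_3]\rangle$ and $\kappa=\langle e_1,e_2\rangle\langle e_2,e_3\rangle\langle e_3,e_1\rangle$. Let $A$ and $A'$ be the restrictions of $e_1e_2e_3$ and $e_1e_3e_2$ to the $m$-dimensional space $e_1V$. By \eqref{eZe},
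$$e_1[e_2,e_3]e_1=\tau e_1,\qquad e_1e_2e_3e_1e_3e_2e_1=\kappa e_1.$$
That is, $A-A'=\tau I$ and $AA'=\kappa I$. So $A$ is annihilated by the polynomial
$$Q(\lambda)=\lambda^2-\tau\lambda-\kappa.$$
We claim that both roots of $Q$ are eigenvalues of $A$. This is clear if the roots coincide. If they are distinct, it suffices to write $\frac1m\tr A$ as a convex combination of them with non-zero coefficients. Note that $\tr A=\tr_V(e_1e_2e_3)$ and $\tr A'=\tr_V(e_1e_3e_2)$.

\emph{Case 1: $\g_\C$ is not of type $\mathsf A$.} The expression $\tr_V(Z_1Z_2Z_3+Z_1Z_3Z_2)$ is an invariant symmetric trilinear form on $\g_\C$. It vanishes, since $\g_\C$ is simple and has no invariant polynomial of degree three. So $\tr A+\tr A'=0$, and $\frac1m\tr A=\tau/2$ is the midpoint of the two roots.

\emph{Case 2: $\g_\C=\mathfrak{sl}(n,\C)$.} Then $V_\C=\wedge^p\C^n$, and $2\leqslant p\leqslant n-2$ because projective spaces are excluded. The $e_i$ are $n\times n$ matrices of rank one, and $\langle\cdot,\cdot\rangle$ is the trace form of $\C^n$. Let $t_+=\tr_{\C^n}(e_1e_2e_3)$ and $t_-=\tr_{\C^n}(e_1e_3e_2)$. Then $\tau=t_+-t_-$ and $\kappa=t_+t_-$, so the roots of $Q$ are $t_+$ and $-t_-$.

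The invariant trilinear forms on $\g_\C$ are spanned by $\tr_{\C^n}(Z_1Z_2Z_3)$ and $\tr_{\C^n}(Z_1Z_3Z_2)$. Evaluating $\tr_V(Z_1Z_2Z_3)$ on the triples of elementary matrices $(E_{12},E_{23},E_{31})$ and $(E_{12},E_{31},E_{23})$ determines its two coefficients, and gives
\begin{equation}\label{trace}
\tr A=\binom{n-3}{p-1}t_+ +\binom{n-3}{p-2}(-t_-).
\end{equation}
Both binomial coefficients are positive, and their sum is $\binom{n-2}{p-1}=m$. The claim is proved.

The endomorphism $e_1e_2e_3$ of $V$ is positive, and its non-zero eigenvalues are those of $A$. By the claim, its spectral radius $r$ is the largest modulus of a root of $Q$. If $r=0$, then $\tau=0$. If $r>0$, then $r$ is a root of $Q$ by Theorem \ref{PF}, and the other root $\tau-r$ is at least $-r$. In either case $\tau\geqslant0$. Exchanging $e_2$ and $e_3$ gives $\tau\leqslant0$.
\end{proof}

With these lemmas in hand we return to the main theorem.
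\medskip

\noindent\textbf{Theorem \ref{main}:} \emph{Let $X=G/P$ be a flag manifold of real type, other than the space of lines or of hyperplanes for $\mathsf{PSL}(n,\R)$. If $\Omega\subset X$ is a proper quasi-homogeneous domain, then the unipotent radical of $P$ is abelian and $\Omega$ is symmetric.}

\begin{proof}
The unipotent radical is abelian by Lemma \ref{normal}. Let $\h$ be the Lie algebra of $\Aut(\Omega)$ and let $\q$ be the linear span of $\mathcal E$.

\emph{Step 1: $\h=\q^\perp$.} If $Z\in\q^\perp$, then the flow of $Z$ preserves $X\smallsetminus\Omega$, by Lemma \ref{normal}(i) and Theorem \ref{BB}. So $Z\in\h$. Conversely, let $Z\in\h$ and $e\in\mathcal E$. The endomorphism
$$e\exp(tZ)e=t\langle e,Z\rangle e+O(t^2)$$
is positive for $t$ of either sign, whence $\langle e,Z\rangle=0$.

The set $\mathcal E$ is invariant under $\Aut(\Omega)$. Together with Lemma \ref{skew}, this yields
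\begin{equation}\label{brackets}
[\h,\q]\subset\q,\qquad[\q,\q]\subset\h.
\end{equation}

\emph{Step 2: $\Omega$ is homogeneous.} Let $\ell$ be a photon through a point $[c]\in\Omega$. By Lemma \ref{cone}, $\ell\cap\Omega$ is an interval with two distinct endpoints $[x_+],[x_-]\in\partial\Omega$. We may assume that $c=x_++x_-$. By Lemma \ref{normal}(ii), there are $e_\pm\in\mathcal E$ with $x_\pm\in e_\pm V$.

We have $e_\pm x_\pm=0$, and \eqref{eZe} shows that $e_\pm$ maps $\g x_\pm$ into $\R x_\pm$. Since $c\in\g x_\pm\cap C$, the vector $e_\pm c$ is a positive multiple of $x_\pm$. After rescaling, $e_\pm c=x_\pm$, and so $e_\pm x_\mp=x_\pm$. It follows that
$$[e_+,e_-]c=x_+-x_-.$$
By \eqref{brackets}, the direction of $\ell$ is tangent to the $\Aut(\Omega)$-orbit of $[c]$. Photon directions span $TX$, so every orbit in $\Omega$ is open. Thus the identity component of $\Aut(\Omega)$ is transitive on $\Omega$. Its stabilizers are compact by Lemma \ref{cone}.

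\emph{Step 3: $\g=\h\oplus\q$.} By \eqref{brackets}, $\h+\q$ is a subalgebra of $\g$ and $\mathfrak r=\h\cap\q$ is an ideal in it. Let $S$ and $R$ be the corresponding connected subgroups of $G$. The open set $S\Omega$ is a single $S$-orbit. In the notation of Step 2, the points $[\exp(te_\pm)c]$, $t\in\R$, cover $\ell$. So $S\Omega$ contains every photon which meets $\Omega$, and hence every photon which meets $S\Omega$. By Fact \ref{chow}, $S\Omega=X$.

Suppose that $r_j[c]\to z\in\partial\Omega$ for some $[c]\in\Omega$ and $r_j\in R$. Choose $s\in S$ with $z\in s\Omega$. Since $R\subset\Aut(\Omega)$ is normal in $S$, it preserves $s\Omega$. Hence $[c]\in s\Omega$. The action of $\Aut(s\Omega)$ on $s\Omega$ is proper, so a subsequence of $(r_j)$ converges in $G$. Its limit preserves $\Omega$, which contradicts $z\in\partial\Omega$.

Therefore $R[c]$ is relatively compact in $\Omega$, and $R$ is relatively compact in $G$. The Killing form is then negative definite on $\mathfrak r$. As $\mathfrak r=\q^\perp\cap\q$, we conclude that $\mathfrak r=0$ and $\g=\h\oplus\q$.

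\emph{Step 4: the symmetries.} By \eqref{brackets}, the linear map $\sigma$ equal to $1$ on $\h$ and to $-1$ on $\q$ is an automorphism of $\g$. Let $\p_c$ be the stabilizer in $\g$ of a point $[c]\in\Omega$, and $\n_c=\p_c^\perp$ its nilradical. Step 2 gives $\h+\p_c=\g$, that is, $\q\cap\n_c=0$.

Both $\n_c\cap\sigma\p_c$ and its image under $\sigma$ are ideals of $\p_c\cap\sigma\p_c$ consisting of nilpotent elements, and so is their sum. Hence, for $Z\in\n_c\cap\sigma\p_c$, the element $Z+\sigma Z$ is nilpotent. It lies in $\h\cap\p_c$, the Lie algebra of a compact group, so it is zero. Then $Z\in\q\cap\n_c=0$. This shows that the parabolic subalgebra $\sigma\p_c$ is opposite to $\p_c$:
$$\g=\sigma\n_c\oplus\mathfrak l\oplus\n_c,\qquad\mathfrak l=\p_c\cap\sigma\p_c.$$
Since $\n_c$ is abelian, the map equal to $1$ on $\mathfrak l$ and to $-1$ on $\sigma\n_c\oplus\n_c$ is an automorphism of $\g$. It induces an involution of $X$ which fixes $[c]$ with differential $-1$. It commutes with $\sigma$, so it preserves $\h$, and hence the orbit $\Omega$ of $[c]$.
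\end{proof}

\noindent\emph{Proof of Corollary \ref{split}.} Suppose that $G/P$ contains a proper quasi-homogeneous domain. By Zimmer's theorem \cite{Zimmer}, recalled in the introduction, $P$ is maximal. Since $G$ is split, $G/P$ is of real type, and Theorem \ref{main} applies. \qed
\medskip

\noindent\emph{Proof of Corollary \ref{grass}.} Cocompactness passes to subgroups of finite index, so we may take $G=\mathsf{PSL}(p+q,\R)$. We keep the notation of Step 4 above. In a suitable basis $[c]$ is the plane $\R^p\oplus0$, and $\mathfrak l$ is the algebra of traceless block diagonal matrices.

The involution $\sigma$ exchanges $\n_c$ and $\sigma\n_c$, so it acts by $-1$ on the center of $\mathfrak l$. Its fixed subalgebra in $\mathfrak{sl}(p,\R)\oplus\mathfrak{sl}(q,\R)$ lies in the Lie algebra of a compact group, so it restricts there to a Cartan involution. After changing the bases of $\R^p$ and $\R^q$, we thus have $\sigma(Z)=-Z^t$ on $\mathfrak l$.

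An automorphism of $\g$ which is trivial on $\mathfrak l$ acts by mutually inverse real scalars on the two off-diagonal blocks. Therefore $\sigma(Z)=-J^{-1}Z^tJ$ on $\g$, where $J=\mathrm{diag}(I_p,sI_q)$ and $s\neq0$. So $\h$ is the orthogonal Lie algebra of $J$. Since $\Omega$ is not compact, $s<0$, and $\Omega$ is the set of $p$-planes on which $J$ is positive definite.

Now let $M$ be a manifold as in the statement. Its holonomy group acts cocompactly on its developing image, which we may therefore take to be $\mathcal B_{p,q}$. The invariant Riemannian metric of $\mathcal B_{p,q}$ induces a metric on $M$, and this metric is complete because $M$ is closed. So the developing map is a covering of $\mathcal B_{p,q}$. It is a diffeomorphism since $\mathcal B_{p,q}$ is contractible. \qed

\section{Examples}

We first illustrate the proof on $\mathcal B_{p,q}$. We then look at two settings, outside the scope of Theorem \ref{main}, in which its conclusion is false.

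\begin{example}
Let $b$ be the standard symmetric bilinear form of signature $(p,q)$. For a non-zero isotropic vector $u$, put $e_u(w)=b(u,w)u$. If $w_t=\exp(te_u)w$, then
$$b(w_t,w_t)=b(w,w)+2t\,b(u,w)^2.$$
So $\exp(te_u)$ maps $\mathcal B_{p,q}$ into itself for $t\geqslant0$. Letting $t\to\infty$ shows that $e_u\in\mathcal E$. The $e_u$ span the traceless $b$-self-adjoint endomorphisms. This space is $\q$, and its orthogonal is $\h=\mathfrak{so}(p,q)$. For three such elements, the numbers $t_+$ and $t_-$ of Lemma \ref{skew} are both equal to $b(u_1,u_2)b(u_2,u_3)b(u_3,u_1)$.
\end{example}

\begin{example}
Let $\Omega=\PP(C)$ be a properly convex domain of $\PP(\R^n)$, $n\geqslant3$. If $u\in\partial C$ and $\varphi$ is a supporting linear form at $u$, positive on $C$, then $w\mapsto\varphi(w)u$ is a positive nilpotent endomorphism. However, for $p=1$ the second coefficient in \eqref{trace} is zero. The only eigenvalue of $A$ is $t_+$, and positivity imposes no equation on the triple ratio $t_+/t_-$. This leaves room for the non-homogeneous divisible convex sets of \cite{Bsurvey}.
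\end{example}

\begin{example}
The Riemann sphere is the flag manifold of $\mathsf{PSL}(2,\C)$, defined by a root of multiplicity two. Let $\Gamma$ be a quasi-Fuchsian closed surface group which is not Fuchsian. Each component of its domain of discontinuity is proper and divisible, and is not homogeneous. Hence the multiplicity hypothesis cannot simply be dropped from Theorem \ref{main}.
\end{example}

\end{document}
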